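\documentclass{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\sn}{\mathsf s}
\newcommand{\cs}{\mathsf c}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Singular minimizers of isotropic integrals]{Failure of everywhere regularity for convex isotropic variational integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Uhlenbeck's regularity theorem does not extend from functions of $|Du|$ to convex integrands that are invariant under all rotations of the domain and of the target. For every large $p$ we construct a smooth, uniformly convex, orthogonally invariant norm on $3\times3$ matrices such that $\int\|Du\|^p\,dx$ has a minimizer $u:\R^3\to\R^3$ with unbounded gradient. In dimension $n\ge5$ we construct singular minimizers of isotropic integrands with quadratic growth, with $p$-growth for every $p>1$, and with double phase growth.
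\end{abstract}

\keywords{elliptic system; isotropic integrand; Uhlenbeck structure; singular minimizer; double phase.}

\maketitle

\section{Introduction}

We consider elliptic systems of variational type,
\begin{equation}\label{system}
\dv DF(Du)=0\quad\text{in }\Omega\subset\R^n,
\end{equation}
where $u:\Omega\to\R^N$. The integrand $F\in C^1(\R^{N\times n})$ is smooth away from the origin and satisfies
\begin{equation}\label{F1}\tag{F1}
\nu|P|^{p-2}|X|^2\le D^2F(P)[X,X]\le L|P|^{p-2}|X|^2\qquad(P\ne0)
\end{equation}
for some $p>1$ and $0<\nu\le L$. It is also \emph{isotropic}:
\begin{equation}\label{F2}\tag{F2}
F(QPR)=F(P)\qquad\text{for all }Q\in O(N),\ R\in O(n).
\end{equation}
Equivalently, $F(P)$ depends only on the singular values of $P$. By strict convexity, a weak solution $u\in W^{1,p}_{\rm loc}$ of \eqref{system} is, on every ball, the unique minimizer of $\int F(Du)\,dx$ with its own boundary values.

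For $N=1$ or $n=2$, condition \eqref{F1} implies that $Du$ is H\"older continuous. In the other dimensions this fails. The first singular minimizer is due to Ne\v cas \cite{Ne}. \v Sver\'ak and Yan \cite{SY1,SY2} found examples with $n=3$, $N=5$, as well as non-Lipschitz ones, and Mooney and Savin \cite{MS} reached $n=3$, $N=2$. Recently Guerra and Tione \cite{GT} gave a planar example for a polyconvex integrand. For general systems one therefore proves partial regularity. This was done for degenerate problems by Duzaar and Mingione \cite{DM}, and for degenerate systems of double phase type by Ok, Scilla and Stroffolini \cite{OSS}. See \cite{Mi,DKMS} for the size of the singular set.

The main exception is the class $F(P)=\phi(|P|)$, where $|P|$ is the Euclidean norm. Here $Du$ is H\"older continuous everywhere, by the theorem of Uhlenbeck \cite{U} and its extensions \cite{T,DSV,Ok}. The same holds for the model double phase energy \cite{CM,BCM}. This hypothesis is often described as an isotropic structure, for instance in \cite{OSS}, but it is much more restrictive than \eqref{F2}. The isotropic energies of nonlinear elasticity, whose regularity is a long-standing problem \cite{Ba}, depend on all the singular values. So do the Schatten energies used by Daskalopoulos and Uhlenbeck \cite{DU} to approximate best Lipschitz maps. This raises the question whether isotropy itself is enough to pass from partial to everywhere regularity.

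There is some evidence for a positive answer. If $p=2$, then \eqref{F2} gives $DF(P)=PS(P)$ with $\nu I\le S\le LI$. Each component of $u$ then solves a scalar equation and is H\"older continuous by De Giorgi's theorem. Moreover, the standard example is ruled out. Up to a constant factor, the gradient of the map $x\otimes x/|x|-|x|I/n$ used in \cite{SY1} has radial singular value $1$ and tangential singular values $\lambda>1$. For isotropic $F$ the system reduces to the relation $\sigma_{\rm rad}=\lambda\sigma_{\rm tan}$ between the principal stresses, whereas convexity forces $0<\sigma_{\rm rad}<\sigma_{\rm tan}$. To our knowledge, no singular solution under \eqref{F1}--\eqref{F2} was known in any dimension. We show that the answer is negative, already for maps from $\R^3$ to $\R^3$.

As in \cite{SY1,MS}, we construct the solution and its stress first and the integrand afterwards. Isotropy makes this much more rigid. The stress must have the same principal directions as $Du$, and its principal values must be ordered in the same way. In dimension three we take $u$ close to the identity and let $p\to\infty$, which leads to an incompressible model. We solve the model with a field whose direction of maximal strain is almost radial in a thin cone around the axis. In this cone the stress can fall almost to zero while the strain hardly changes. Seen from outside, the cone acts as a line force, and this force sustains a nonlinear homogeneous solution. In dimension five we start instead from a scalar function that Mooney \cite{Mo} showed to minimize a degenerate functional. Following an idea of \cite{MS}, we remove the degeneracy with the help of further components.

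The results are stated in Section~\ref{sec:main}. Section~\ref{sec:prelim} contains an extension lemma for isotropic convex functions, and Section~\ref{sec:model} treats the incompressible model. The two theorems are proved in Sections~\ref{sec:proof1} and~\ref{sec:proof2}.

\subsection{Main results}\label{sec:main}

\begin{theorem}\label{thm1}
There exists $p_0$ such that for all $p\ge p_0$, $n\ge3$ and $N\ge3$ there is a norm $\|\cdot\|$ on $\R^{N\times n}$ with the following properties. The integrand $F(P)=\|P\|^p$ satisfies \eqref{F1} and \eqref{F2}, and \eqref{system} has a weak solution $u\in W^{1,p}_{\rm loc}(\R^n;\R^N)$ whose gradient is unbounded near every point of an $(n-3)$-dimensional subspace.

For $n=N=3$ the solution is a homeomorphism of $\R^3$, homogeneous of some degree $\gamma\in(0,1)$, and smooth with $\det Du>0$ away from the origin.
\end{theorem}

In higher dimensions no restriction on the growth is needed.

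\begin{theorem}\label{thm2}
Let $n\ge5$ and $N\ge3$. There is an isotropic $F\in C^\infty(\R^{N\times n})$ with $\nu I\le D^2F\le LI$ such that \eqref{system} has a Lipschitz solution on $\R^n$ whose gradient is discontinuous at every point of an $(n-4)$-dimensional subspace.
\end{theorem}

\begin{corollary}\label{cor}
Let $n\ge5$ and $N\ge3$. For every $p>1$ the map of Theorem~\ref{thm2} solves \eqref{system} for an integrand satisfying \eqref{F1} and \eqref{F2}. If moreover $q>p$ and $a\ge0$ is bounded and H\"older continuous, the same map solves a system $\dv D_PF(x,Du)=0$ in which $F(x,\cdot)$ is isotropic and $D_PF$ satisfies the conditions {\rm(A1)--(A5)} of \cite{OSS} for $H(x,t)=t^p+a(x)t^q$.
\end{corollary}

\begin{remark}
The dimension $n=3$ in Theorem~\ref{thm1} is optimal. Corollary~\ref{cor} shows that isotropy does not remove the exceptional set in the main theorem of \cite{OSS}. Our proof gives no explicit $p_0$. It leaves open the case $N=2$, the case $n\in\{3,4\}$ with $p<p_0$, and the regularity problem for the Schatten norms themselves.
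\end{remark}

\section{Preliminaries and auxiliary results}\label{sec:prelim}

\subsection{Basic notation}
We write $\one=(1,1,1)$, and $\Pi$ for the orthogonal projection of $\R^3$ onto $\{y_1=y_2\}$. A dot denotes the derivative with respect to a parameter $t\in[0,1]$. For $\lambda,\sigma\in C^1([0,1];\R^3)$ we define $\B=\B[\lambda,\sigma]$ by
\begin{equation}\label{B}
(t_1-t_0)^2\B(t_0,t_1)=\int_{t_0}^{t_1}(\sigma(t)-\sigma(t_0))\cdot\dot\lambda(t)\,dt=\int_{t_0}^{t_1}\dot\sigma(t)\cdot(\lambda(t_1)-\lambda(t))\,dt
\end{equation}
and $\B(t,t)=\frac12\dot\sigma(t)\cdot\dot\lambda(t)$. The map $(\lambda,\sigma)\mapsto\B$ is bilinear and bounded from $C^1\times C^1$ to $C([0,1]^2)$.

\subsection{Some basic facts on isotropic functions}\label{sec:iso}
Let $m=\min\{n,N\}$. A function $f$ on $\R^m$ is called \emph{symmetric} if it is invariant under permutations and sign changes of the variables. Evaluating $f$ at the singular values of $P$ defines an isotropic function $F(P)$. We use the following known facts.
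\begin{itemize}
\item[(a)] $F$ is convex if and only if $f$ is convex \cite{Le}.
\item[(b)] If $f$ is smooth, then so is $F$. Indeed, by \cite{Sc}, $f$ is a smooth function of the elementary symmetric polynomials in the squares of its variables, and these are polynomials in $P$.
\item[(c)] If $f$ is smooth and convex, then $DF(Q\diag(y)R)=Q\diag(Df(y))R$ for orthogonal $Q,R$ \cite{Le}.
\end{itemize}
Applying (a) to $f-\frac\nu2|y|^2$ and $\frac L2|y|^2-f$ shows that $\nu I\le D^2f\le LI$ implies $\nu I\le D^2F\le LI$.

\subsection{Convex extension}
In our examples the singular values $\lambda$ of $Du$ and the principal stresses $\sigma$ depend on one parameter.

\begin{definition}
A pair of smooth maps $\lambda,\sigma:[0,1]\to(0,\infty)^3$ is \emph{admissible} if:
\begin{itemize}
\item[(C1)] $\B[\lambda,\sigma]>0$ on $[0,1]^2$;
\item[(C2)] $(\lambda_i-\lambda_j)(\sigma_i-\sigma_j)>0$ for $i\ne j$, with the single exception that $\lambda_1=\lambda_2$ and $\sigma_1=\sigma_2$ at $t=0$;
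\item[(C3)] $(\dot\lambda_2-\dot\lambda_1)(\dot\sigma_2-\dot\sigma_1)>0$ and $\Pi\dot\lambda\cdot\Pi\dot\sigma>0$ at $t=0$.
\end{itemize}
\end{definition}

The next lemma adapts \cite[Lemma~2.1]{MS} to a curve that meets a plane of symmetry.

\begin{lemma}\label{lem:ext}
Let $(\lambda,\sigma)$ be admissible and $m\ge3$. There is a smooth symmetric $f:\R^m\to\R$ such that $\nu I\le D^2f\le LI$ for some $0<\nu\le L$, and $Df(\lambda(t),0)=(\sigma(t),0)$ for all $t$.
\end{lemma}

\begin{proof}
\emph{Step 1. Local extension.} By (C1), $\lambda$ is an embedding; let $\Gamma$ be its image. Put $J(y)=(\Pi y,(y_2-y_1)^2)$. By (C2) and (C3), $J\circ\lambda$ is a smooth embedded arc, and
\[
\Big(\Pi\sigma,\ \frac{\sigma_2-\sigma_1}{4(\lambda_2-\lambda_1)}\Big)
\]
is a smooth vector field along it. Choose a smooth function $\tilde g$ near the arc whose gradient on the arc is this field. Let $d$ be the distance to a slight prolongation of the arc, and set $g=(\tilde g+Md^2)\circ J$. Then $g$ is invariant under the exchange of $y_1$ and $y_2$, and $Dg(\lambda)=\sigma$.

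The Hessian of $d^2\circ J$ at $\lambda(t)$ is nonnegative. Its kernel is spanned by $\dot\lambda(t)$ if $t>0$, and by $\Pi\dot\lambda(0)$ and $(I-\Pi)\dot\lambda(0)$ if $t=0$. The Hessian of $\tilde g\circ J$ maps $\dot\lambda$ to $\dot\sigma$, and at $t=0$ it commutes with $\Pi$. By (C1) and (C3) it is positive definite on that kernel. Compactness of $[0,1]\times S^2$ now gives $D^2g>0$ on $\Gamma$ for large $M$.

\emph{Step 2. Symmetrization.} Add $\sum_{i>3}y_i^2$ to $g$, and let $K\subset\R^m$ be the orbit of $\Gamma\times\{0\}$ under signed permutations. By (C2), distinct points of $\Gamma\times\{0\}$ have distinct orbits, and $g$ is invariant under the stabilizer of each such point. Hence $g$ extends to a smooth symmetric function near $K$. If $x=(\lambda(t_0),0)$ and $y$ lies in the orbit of $\bar y=(\lambda(t_1),0)$, then
\[
g(y)-g(x)-Dg(x)\cdot(y-x)=(t_1-t_0)^2\B(t_0,t_1)+(\sigma(t_0),0)\cdot(\bar y-y).
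\]
By (C2) and the rearrangement inequality, the last term is nonnegative, and it is positive if $t_0=t_1$ and $y\ne x$. So the left-hand side is positive for all distinct $x,y\in K$. Since also $D^2g>0$ on $K$, there are a compact neighbourhood $U$ of $K$ and $c>0$ such that it is at least $c|y-x|^2$ for $x,y\in U$.

\emph{Step 3. Global extension.} Let
\[
f_1(y)=\max_{x\in U}\big\{g(x)+Dg(x)\cdot(y-x)+c|y-x|^2\big\}.
\]
Then $f_1=g$ on $U$, and $f_1-c|y|^2$ is convex and Lipschitz. A mollification $f_2$ of $f_1$ therefore has bounded Hessian, with $D^2f_2\ge2cI$. Take $\zeta\in C_c^\infty(\operatorname{int}U)$ equal to $1$ near $K$. If the mollification radius is small, the Hessian of $\zeta g+(1-\zeta)f_2$ is at least $cI$. The average of this function over all signed permutations is the required $f$.
\end{proof}

\section{The incompressible model}\label{sec:model}

\subsection{Axisymmetric fields}
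Let $(r,\vartheta,\varphi)$ be spherical coordinates in $\R^3$, with frame $e_r,e_\vartheta,e_\varphi$, and let $t=\sin^2\vartheta$. A smooth function $b(t)$ determines a divergence-free field $v=r(\alpha e_r+\beta e_\vartheta)$ through
\begin{equation}\label{v}
\beta=b\sin\vartheta\cos\vartheta,\qquad-3\alpha=\partial_\vartheta\beta+\beta\cot\vartheta=(2-3t)b+2t(1-t)\dot b.
\end{equation}
The nonzero components of its symmetric gradient $\varepsilon$ are
\[
\varepsilon_{rr}=\alpha,\qquad\varepsilon_{r\vartheta}=\tfrac12\partial_\vartheta\alpha,\qquad\varepsilon_{\vartheta\vartheta}=\alpha+\partial_\vartheta\beta,\qquad\varepsilon_{\varphi\varphi}=\alpha+\beta\cot\vartheta.
\]
Let $E_1\le E_3$ be the eigenvalues of the $(r,\vartheta)$ block, let $E_2=\varepsilon_{\varphi\varphi}$, and put $E=(E_1,E_2,E_3)$. Note that $E\cdot\one=0$.

Given a function $\mu(t)$ and a constant $c$, consider a stress $(c\log r+\pi(t))I+\mu\varepsilon+\chi(t)\,e_\varphi\otimes e_\varphi$. The radial component of its divergence vanishes exactly when
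\begin{equation}\label{chi}
\chi=c+3\mu\alpha+\frac{\partial_\vartheta(\mu\sin\vartheta\,\partial_\vartheta\alpha)}{2\sin\vartheta}.
\end{equation}
We take \eqref{chi} as the definition of $\chi$. The angular component only determines $\pi$. Up to a multiple of $\one$, the principal stresses are
\[
Z=(0,Y,\Sigma),\qquad Y=\mu(E_2-E_1)+\chi,\qquad\Sigma=\mu(E_3-E_1).
\]
For fixed $b$, the vector $Z$ is linear in $(\mu,c)$. The aim of this section is the following result.

\begin{proposition}\label{prop:model}
There are polynomials $b,\mu$ and a constant $c<0$ such that, as functions of $t$:
\begin{itemize}
\item[(i)] $\B[E,Z]>0$ on $[0,1]^2$;
\item[(ii)] $E_2<E_3$ on $[0,1]$, $E_1<E_2$ on $(0,1)$, and $E_2-E_1$ has simple zeros at $0$ and $1$;
\item[(iii)] $Y<\Sigma$ on $[0,1]$, $Y>0$ on $(0,1]$, and $Y$ has a simple zero at $0$;
\item[(iv)] $\Pi\dot E\cdot\Pi\dot Z>0$ at $0$.
\end{itemize}
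\end{proposition}

For the proof we use the variable $\rho=\tan\vartheta\in[0,\infty]$, so that $t=\rho^2/(1+\rho^2)$. In the rest of this section, primes, arguments and intervals refer to $\rho$ unless $t$ is mentioned. For a function $q(\rho)$ with $q(0)=0$ set
\begin{equation}\label{q}
j=-\int_0^\rho y^3q'\,dy,\qquad k=-\frac j{\rho^2},\qquad E_2=-\frac13+\int_0^\rho\frac ky\,dy,\qquad w=\frac23+\int_0^\rho q\,dy.
\end{equation}
Since $(2E_2+k)'=\rho q'$, the field $v=(E_2x_1,E_2x_2,wx_3)$ is divergence-free. It has the form \eqref{v} with $b=E_2-w$. In the horizontal and vertical directions of a meridian plane,
\[
\varepsilon=\begin{pmatrix}E_2+k&T/2\\T/2&-2E_2-k\end{pmatrix},\qquad T=q-\rho k.
\]
Let $\Delta=-3E_2-2k$ be the difference of the diagonal entries. It will always be close to $1$, and
\begin{equation}\label{DT}
\Delta'=k/\rho-2\rho q',\qquad T'=(1-\rho^2)q'+k.
\end{equation}
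The unit eigenvector $\mathbf n$ belonging to $E_3$ has polar angle $\psi=\frac12\arctan(T/\Delta)$. With $\phi=\vartheta-\psi$, put
\[
\sn=\frac{\sin\phi}{\cos\vartheta}=\rho\cos\psi-\sin\psi,\qquad\cs=\frac{\cos\phi}{\cos\vartheta}=\cos\psi+\rho\sin\psi.
\]
Using $E_3'=\mathbf n\cdot\varepsilon'\mathbf n$ we get
\begin{equation}\label{E}
E_2-E_1=\tfrac12T\tan\psi-k,\qquad E_3'=\sn\,(E_2'\sin\psi-\cs q').
\end{equation}
The quantity $\Xi=-(1+\rho^2)\varepsilon_{r\vartheta}$ satisfies
\begin{equation}\label{Xi}
\begin{gathered}
\Xi=-\rho\dot\alpha=\rho\Delta-\tfrac12(1-\rho^2)T=\sn\cs\sqrt{\Delta^2+T^2},\\
\Xi'=\Delta+\rho T+\tfrac12(1+\rho^2)k-\tfrac12(1+\rho^2)^2q'.
\end{gathered}
\end{equation}
Finally, the stress equals $\Sigma\,\mathbf n\otimes\mathbf n+Ye_\varphi\otimes e_\varphi$ up to a multiple of $I$. So \eqref{chi} reads
\[
Y=c+\Sigma(3\cos^2\phi-1)-\frac{\partial_\vartheta(\Sigma\sin\phi\cos\phi\sin\vartheta)}{\sin\vartheta},
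\]
that is,
\begin{equation}\label{Y}
Y=c+G\Sigma-\sn\cs\,\Sigma',\qquad G=\frac{\cs\sin\psi}\rho+(\cs^2-\sn^2)\psi'.
\end{equation}

\subsection{The outer profile}
We first construct the linearized solution on $\rho\ge1$. Fix $\eta=10^{-3}$ and a small $\delta>0$. Choose a smooth function $\hat q$ such that
\begin{itemize}
\item $\hat q=1$ on $(0,1]$, and $\hat q=-2\eta\rho^{-5}$ on $[1+\delta,\infty)$;
\item $\hat q$ is concave and strictly decreasing on $[1,1+\delta/2]$, with $\hat q(1+\delta/2)=\frac12$;
\item $-10/\delta\le\hat q'\le10\eta\rho^{-6}$ everywhere.
\end{itemize}
Define $1<\rho_1<\dots<\rho_4=1+\delta/2$ by $\hat q(\rho_i)=1-i/8$, and set
\[
\hat j=-\int_1^\rho y^3\hat q'\,dy,\qquad\hat G=\hat j+\frac{\hat q}\rho+(1-\rho^2)^2\hat q',\qquad\hat E_2=-\int_1^\rho\frac{\hat j}{y^3}\,dy,\qquad\hat E_3=-\int_1^\rho y\hat q'\,dy.
\]
Then $\hat j\ge0$, and $\hat j\ge\frac12-5\eta$ on $[\rho_4,\infty)$. On $[1,1+\delta]$ we have $\hat j=1-\hat q+O(\delta)$, and hence $\hat G=1+O(\delta)$. On $[1+\delta,\infty)$,
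\[
\hat j=j_\infty+5\eta\rho^{-2},\qquad\hat G=j_\infty+\eta(15\rho^{-2}-20\rho^{-4}+8\rho^{-6}),\qquad j_\infty=1-3\eta+O(\delta).
\]

Let $\hat Y$ be smooth, constant on $[1,\rho_2]$ and equal to $j_\infty+\eta\rho^{-2}$ on $[\rho_3,\infty)$, with $-2\eta\rho^{-3}\le\hat Y'\le0$. Define $\hat\Sigma$ by
\[
\rho\hat\Sigma'=\hat G-\hat Y,\qquad\hat\Sigma(1)=0.
\]
On $[1,1+\delta]$ we have $\hat Y=1-2\eta+O(\delta)$ and $\rho^3\hat\Sigma'=2\eta+O(\delta)$. Beyond this interval $\rho^3\hat\Sigma'=\eta(14-20\rho^{-2}+8\rho^{-4})$. We fix $\delta$ so small that
\begin{equation}\label{outer}
\tfrac12\le\hat Y(1)\le1-\eta,\qquad\eta\le\rho^3\hat\Sigma'\le14\eta\quad\text{on }[1,\infty).
\end{equation}
The functions $\hat G,\hat E_i,\hat Y,\hat\Sigma$ are smooth in $t\in[\frac12,1]$. Since $dt/d\rho\sim2\rho^{-3}$ at infinity, $\hat\Sigma$ has positive $t$-derivative up to $t=1$. The slope $\hat\varsigma=\hat Y'/\hat\Sigma'$ lies in $[-2,0]$, and $\hat\varsigma\le-\frac17$ on $[\rho_3,\infty]$.

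For a constant $\varsigma\le0$ let $\hat\ell_\varsigma=\hat E_3+\varsigma\hat E_2$, so that $\hat\ell_\varsigma'=-\rho\hat q'+|\varsigma|\hat j\rho^{-3}$. Then
\begin{equation}\label{lhat}
\hat\ell_\varsigma'>0\ \text{ on }(1,\rho_4],\qquad\hat\ell_\varsigma-\hat\ell_\varsigma(\rho_3)\ge\tfrac18-\tfrac52\eta>0\ \text{ on }[\rho_4,\infty].
\end{equation}
If $\varsigma\le-\frac17$, then also $\rho^3\hat\ell_\varsigma'\ge\frac17(\frac12-5\eta)-10\eta>0$ on $[\rho_4,\infty)$. We use \eqref{lhat} when $\rho\le\rho_3$, and both facts when $\rho\ge\rho_3$. By compactness there is $c_0>0$ such that
\begin{equation}\label{sephat}
\frac{\hat\ell_{\hat\varsigma(\rho)}(\bar\rho)-\hat\ell_{\hat\varsigma(\rho)}(\rho)}{\bar t-t}\ge c_0\qquad\text{for }\rho\in[\rho_1,\infty],\ \bar\rho\in[1,\infty].
\end{equation}
Here $t,\bar t$ correspond to $\rho,\bar\rho$, and the quotient is a derivative when $\bar t=t$.

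\subsection{The strain}
Let $\epsilon>0$ be small. From now on constants may depend on the outer profile but not on $\epsilon$. Put $\kappa=2(1-\epsilon^2)$. On $[1,\infty)$ let $q=\epsilon\hat q$. On $[0,1]$ let $q$ be a smooth concave function obtained from
\[
\min\{\kappa\sin\vartheta,\ \epsilon\}=\min\Big\{\frac{\kappa\rho}{\sqrt{1+\rho^2}},\ \epsilon\Big\}
\]
by rounding the corner within an interval $[\rho_0,\rho_0+\epsilon^3]$. Thus $\rho_0=\epsilon/2+O(\epsilon^3)$. On $[0,\rho_0]$, formula \eqref{q} gives
\begin{equation}\label{core}
E_2=-\frac13+\frac\kappa2\,\frac{1-\cos\vartheta}{1+\cos\vartheta},\qquad w=\frac23+\kappa\,\frac{1-\cos\vartheta}{\cos\vartheta},\qquad\alpha=tE_2+(1-t)w=\frac23-\epsilon^2t.
\end{equation}
For large $\rho$, both $E_2$ and $w$ are polynomials in $\rho^{-2}$. Hence $b$ is smooth in $t\in[0,1]$.

\begin{lemma}\label{lem:inner}
For small $\epsilon$ and $0<\rho\le1$ we have $E=E(0)+O(\epsilon^2)$, $\sn>0$, $\cs>0$, $E_2'>0$, and
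\[
E_2-E_1\ge\frac{q^2}{10},\qquad E_3'\ge-C\epsilon^2E_2',\qquad G\ge\frac\epsilon2(1-C\epsilon).
\]
Moreover $-\epsilon^4<j(1)<0$, $\ G(0)=\kappa$, $\ \sn\cs=\epsilon^2\rho+O(\rho^3)$ as $\rho\to0$, and $\dot E_3(0)\ne0$.
\end{lemma}

\begin{proof}
Write $f\simeq g$ for $f=(1+O(\epsilon^2))g$. On $(0,1]$ we have $0\le q'\le2$ and
\[
q\simeq\min\{2\rho,\epsilon\},\qquad k=\rho^{-2}\int_0^\rho y^3q'\,dy\simeq\frac{q^4}{32\rho^2}\le\frac{q^2}8.
\]
Hence $E_2'>0$, $E_2=-\frac13+O(\epsilon^2)$, $\Delta\simeq1$, $T\simeq q$, $\psi\simeq q/2$ and $\cs=1+O(\epsilon)$. With \eqref{E}, this gives the claims on $E$, on $E_2-E_1$ and on $j(1)$.

By \eqref{Xi} and \eqref{core}, $\Xi=\epsilon^2\rho$ on $[0,\rho_0]$. On $[\rho_0,\rho_0+\epsilon^3]$ we have $-C\epsilon^2\le\Xi'\le C$, so that $0<\Xi\le C\epsilon^3$. After that $q'=0$ and $\Xi'>0$. Thus $\sn>0$. Where $q'\ne0$ we have $\sn\cs\le C\epsilon^2\rho$ and $E_2'\simeq\rho/2$. The bound on $E_3'$ now follows from \eqref{E}, which also gives $\dot E_3(0)=-\kappa\epsilon^2/2$.

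By \eqref{DT},
\[
2(\Delta^2+T^2)\psi'=q'\big((1-\rho^2)\Delta+2\rho T\big)+k(\Delta-T/\rho).
\]
The first term on the right is nonnegative and vanishes for $\rho\ge\epsilon$, while $\cs^2>\sn^2$ for $\rho\le\epsilon$. The second term is $O(\epsilon q)$. Therefore $G\ge(1-C\epsilon)q/(2\rho)$, and $q/\rho\ge\epsilon$ by concavity. Finally $G(0)=2\psi'(0)=\kappa$.
\end{proof}

On $[1,\infty]$ we have $j=j(1)+\epsilon\hat j$, $\rho T=j(1)+\epsilon(\rho\hat q+\hat j)$ and $\Delta=1+O(\epsilon)$. Hence $\rho\psi=\frac\epsilon2(\rho\hat q+\hat j)+O(\epsilon^2)$, and
\begin{equation}\label{asym}
\frac{\sn\cs}\rho=1+O(\epsilon),\qquad G=\frac\epsilon2\hat G+O(\epsilon^2),\qquad E_i=E_i(0)+\epsilon\hat E_i+O(\epsilon^2)\quad(i=2,3).
\end{equation}
These expansions hold with all $t$-derivatives up to $t=1$, because $\rho^{-2}$ is smooth in $t$ there and $\rho\partial_\rho=2t(1-t)\partial_t$. By \eqref{E}, $E_2-E_1\ge\epsilon^2/C-\epsilon^4$ on $[1,\rho_4]$, while $\rho^2(E_2-E_1)$ is bounded and at least $\epsilon/4$ on $[\rho_4,\infty)$. Together with Lemma~\ref{lem:inner}, this shows that $E$ satisfies Proposition~\ref{prop:model}(ii).

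\subsection{The stress}
We first construct a stress with $c=0$ that degenerates on the axis.

\begin{lemma}\label{lem:stress}
For small $\epsilon$ there is a function $\Sigma_0$, of class $C^3$ in $t\in[0,1]$, with the following properties. Let $Y_0$ be given by \eqref{Y} with $c=0$, and let $Z_0=(0,Y_0,\Sigma_0)$. Then $Z_0=\dot Z_0=0$ at $t=0$, $\ 0<Y_0<\Sigma_0$ for $t\in(0,1]$, and $\B[E,Z_0]>0$ except at $(0,0)$.
\end{lemma}

\begin{proof}
\emph{Step 1. Construction.} Let $\theta=\epsilon\hat Y(1)/2$ and solve
\[
\sn\cs\,\Sigma'=(G-\theta)\Sigma\quad\text{on }(0,\rho_2],\qquad\Sigma(1)=2.
\]
By Lemma~\ref{lem:inner} and \eqref{outer}, $\Sigma'>0$ on $(0,1]$. Near the axis $\Sigma$ is $t^M$ times a smooth function of $t$, where $M=(\kappa-\theta)/(2\epsilon^2)>3$. By \eqref{asym}, $\Sigma=2+\epsilon\hat\Sigma+O(\epsilon^2)$ on $[1,\rho_2]$.

Let $\Sigma_0=\Sigma$ on $[0,\rho_1]$ and $\Sigma_0=2+\epsilon\hat\Sigma$ on $[\rho_2,\infty]$, and interpolate between them with a fixed cut-off function. By \eqref{Y} and \eqref{asym},
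\[
Y_0=\theta\Sigma_0\ \text{ on }[0,\rho_1],\qquad\Sigma_0=2+\epsilon\hat\Sigma+O(\epsilon^2),\quad Y_0=\epsilon\hat Y+O(\epsilon^2)\ \text{ on }[1,\infty],
\]
again with $t$-derivatives. Hence $0<Y_0<\Sigma_0$ and $\dot\Sigma_0>0$ for $t\in(0,1]$. The slope $\varsigma=\dot Y_0/\dot\Sigma_0$ equals $\theta$ on $(0,\rho_1]$ and $\hat\varsigma+O(\epsilon)$ on $[\rho_1,\infty]$.

\emph{Step 2. Convexity.} Put $\ell_\varsigma=E_3+\varsigma E_2$. Since $\dot Z_0=\dot\Sigma_0\,(0,\varsigma,1)$, the last expression in \eqref{B} shows that it suffices to prove
\begin{equation}\label{sep}
\frac{\ell_{\varsigma(\rho)}(\bar\rho)-\ell_{\varsigma(\rho)}(\rho)}{\bar t-t}>0\qquad\text{for }\rho\in(0,\infty],\ \bar\rho\in[0,\infty].
\end{equation}

Let first $\rho\ge\rho_1$. For $\bar\rho\ge1$, \eqref{sephat} and \eqref{asym} bound the quotient below by $c_0\epsilon/2$. The case $\bar\rho<1$ follows from the case $\bar\rho=1$, because $E$ oscillates only by $O(\epsilon^2)$ on $[0,1]$.

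Let now $\rho\le\rho_1$, so that $\varsigma(\rho)=\theta$. On $(0,1]$ we have $\ell_\theta'\ge(\theta-C\epsilon^2)E_2'>0$ by Lemma~\ref{lem:inner}. On $[1,\rho_4]$, formula \eqref{E} gives
\[
\ell_\theta'=\epsilon\,\sn\cs\,|\hat q'|+(\theta+\sn\sin\psi)\,\frac{|j(1)|-\epsilon\hat j}{\rho^3}.
\]
Here $0<\theta+\sn\sin\psi\le C\epsilon$, and $\hat j\le C|\hat q'|$ by concavity of $\hat q$. Hence $\ell_\theta'>0$ on all of $(0,\rho_4]$. Finally, $\ell_\theta>\ell_\theta(\rho_3)$ on $[\rho_4,\infty]$, by \eqref{asym} and \eqref{lhat} with $\varsigma=0$. This proves \eqref{sep}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
Fix $\epsilon$ as above. Let $Z_1$ correspond to $\mu\equiv1$ and $c=-\kappa$. On $[0,\rho_0]$, \eqref{chi} and \eqref{core} give
\[
\chi=-\kappa+(2-3\epsilon^2t)-\epsilon^2(2-3t)=0,
\]
so $Z_1=E-E_1\one$ there. In particular $\B[E,Z_1](0,0)=\frac12|\dot E(0)|^2>0$.

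Consider $Z=Z_0+\mu_0Z_1$ with $\mu_0>0$. It corresponds to $\mu=\mu_0+\Sigma_0/(E_3-E_1)$ and $c=-\mu_0\kappa<0$. Near $(0,0)$ we have $\B[E,Z_0]\ge0$ and $\B[E,Z_1]>0$, and elsewhere $\B[E,Z_0]$ has a positive lower bound. So (i) holds for small $\mu_0$. The same reasoning gives (iii). At $t=0$ we have $\Pi\dot E\cdot\Pi\dot Z=\mu_0|\Pi\dot E|^2$, which is positive because $\dot E_3(0)\ne0$. This is (iv), and (ii) was proved above.

It remains to approximate $b$ in $C^4$ and $\mu$ in $C^2$ by polynomials in $t$, and to adjust $c$ so that $\chi(0)=0$. Then $E$ and $Z$ change little in $C^1$, and $Y(0)=0$ is preserved. The identity $E_1=E_2$ at both endpoints is also preserved: there $\varepsilon_{r\vartheta}=0$, while $\varepsilon_{\varphi\varphi}$ equals $\varepsilon_{\vartheta\vartheta}$ at $t=0$ and $\varepsilon_{rr}$ at $t=1$. All the other conditions are open.
\end{proof}

\section{Proof of Theorem~\ref{thm1}}\label{sec:proof1}

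\emph{Step 1. The ansatz.} We keep the polynomials $\alpha$ and $\mu$ given by Proposition~\ref{prop:model}, and treat $b$ and $c$ as unknowns. For small $\tau>0$ put
\[
p=\tau^{-2},\qquad\gamma=1+\tau^3c,\qquad\Theta=\vartheta+\tau^2\beta,\qquad\beta=b(t)\sin\vartheta\cos\vartheta,
\]
\[
u=r^\gamma e^{\tau^2\alpha}(\sin\Theta\cos\varphi,\ \sin\Theta\sin\varphi,\ \cos\Theta).
\]
On $r=1$, the matrix $g=Du^TDu$ is given in the spherical frame by
\begin{equation}\label{g}
g=e^{2\tau^2\alpha}\begin{pmatrix}\gamma^2&\gamma\tau^2\partial_\vartheta\alpha&0\\\gamma\tau^2\partial_\vartheta\alpha&\tau^4(\partial_\vartheta\alpha)^2+(\partial_\vartheta\Theta)^2&0\\0&0&\sin^2\Theta/\sin^2\vartheta\end{pmatrix}=:I+2\tau^2\mathbf E.
\end{equation}
We look for the energy--momentum tensor in the form
\[
\mathbf T=r^{\tau c}(I+\tau\mathbf Z),\qquad\mathbf Z=\pi(t)I+\mu(\mathbf E-\mathbf E_{\vartheta\vartheta}I)+\chi(t)\,e_\varphi\otimes e_\varphi,
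\]
and we define the energy density and the stress by
\[
\Phi=\frac{\tr\mathbf T}{p-3},\qquad\mathbf S=Du^{-T}(\mathbf T+\Phi I).
\]
Since $\mathbf T$ commutes with $g$, we can write $Du=Q\diag(\lambda)R$ and $\mathbf S=Q\diag(\sigma)R$ with the same rotations $Q,R$. Here $\sigma_i=(T_i+\Phi)/\lambda_i$, where $T_i$ are the eigenvalues of $\mathbf T$. The indices are chosen as in Section~\ref{sec:model}. We have $\sigma\cdot\lambda=p\Phi$, and $\mathbf T=Du^T\mathbf S-\Phi I$ gives
\[
\dv\mathbf T=Du^T\dv\mathbf S+\sum_i\sigma_i\nabla\lambda_i-\nabla\Phi.
\]
The radial components of the last two terms cancel, because $\tau c=p(\gamma-1)$. Thus $\dv\mathbf S=0$ follows once $\dv\mathbf T=0$ and $\dot\Phi=\sigma\cdot\dot\lambda$ on $r=1$.

From now on all quantities are evaluated on $r=1$. The radial component of $\dv\mathbf T=0$ is
\begin{equation}\label{chi2}
\chi=c(1+\tau\mathbf Z_{rr})+\mu(2\mathbf E_{rr}-\mathbf E_{\vartheta\vartheta}-\mathbf E_{\varphi\varphi})+\frac{\partial_\vartheta(\mu\sin\vartheta\,\mathbf E_{r\vartheta})}{\sin\vartheta},
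\end{equation}
which we take as the definition of $\chi$. It remains to solve
\begin{gather}
(1+\Phi)\frac d{dt}\frac{\log\det Du}{\tau^2}-\tau\Big(\frac{\tr\dot{\mathbf Z}}{1-3\tau^2}-\tr(\mathbf Zg^{-1}\dot{\mathbf E})\Big)=0,\label{eq1}\\
\chi(0)=0,\label{eq2}\\
\dot\pi+(3+\tau c)\,\mu\,\frac{\mathbf E_{r\vartheta}}{\sin2\vartheta}+\frac{\mu(\mathbf E_{\vartheta\vartheta}-\mathbf E_{\varphi\varphi})-\chi+\chi(0)}{2t}=0.\label{eq3}
\end{gather}
Indeed, \eqref{eq1} is the equation $\sigma\cdot\dot\lambda-\dot\Phi=0$ divided by $\tau^2$, while \eqref{eq2} and \eqref{eq3} give the $\vartheta$-component of $\dv\mathbf T=0$.

\smallskip
\emph{Step 2. Solving the equations.} Let $\mathcal H$ be the space of bounded holomorphic functions on the disc $|t|<2$ that are real for real $t$. Let $\mathcal A$ be the Banach algebra of those $f\in\mathcal H$ with $\dot f\in\mathcal H$. In place of $b$ we use the unknown $\omega=\partial_\vartheta\beta+\beta\cot\vartheta$, in the space
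\[
\mathcal A_0=\Big\{\omega\in\mathcal A:\int_0^1\omega(1-y^2)\,dy=0\Big\}.
\]
Then
\[
b(t)=-\frac1t\int_0^1\omega\big(1-(1-t)y^2\big)\,dy.
\]
Division by $t$ is bounded, in $\mathcal H$ and in $\mathcal A$, on functions vanishing at $0$. So $\omega\mapsto b$ is bounded from $\mathcal A_0$ to $\mathcal A$. We have $\beta^2=t(1-t)b^2$ and
\[
\partial_\vartheta\Theta=1+\tau^2\big(\omega-(1-t)b\big),\qquad\frac{\sin\Theta}{\sin\vartheta}=\cos(\tau^2\beta)+\tau^2(1-t)b\,\frac{\sin(\tau^2\beta)}{\tau^2\beta}.
\]
Hence the diagonal entries of $\mathbf E$ and the function $\tau^{-2}\log\det Du$ are $\mathcal A$-valued analytic functions of $(\omega,c,\tau)$, including at $\tau=0$. Moreover $\mathbf E_{\vartheta\vartheta}=\mathbf E_{\varphi\varphi}$ at $t=0$.

The entry $\mathbf E_{r\vartheta}=\gamma e^{2\tau^2\alpha}\dot\alpha\sqrt{t(1-t)}$ does not involve $\omega$. Therefore \eqref{chi2} defines $\chi\in\mathcal A$ whenever $\pi\in\mathcal A$, with no loss of derivatives. In the last trace in \eqref{eq1} the factor $\sqrt{t(1-t)}$ occurs only multiplied by itself or by its derivative, and both products are polynomials. The left-hand sides of \eqref{eq1}--\eqref{eq3} thus define an analytic map of
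\[
(\omega,c,\pi,\tau)\in\mathcal A_0\times\R\times\{\pi\in\mathcal A:\pi(0)=0\}\times\R
\]
near $\tau=0$, with values in $\mathcal H\times\R\times\mathcal H$.

At $\tau=0$ this map has the form
\[
\big(3\dot\alpha+\dot\omega,\ \ c+L_1(\omega),\ \ \dot\pi+L_2(\omega)\big)
\]
with continuous affine maps $L_1,L_2$. It vanishes for $\omega=-3\alpha$, the constant $c$ of Proposition~\ref{prop:model}, and a suitable $\pi$. Its derivative in $(\omega,c,\pi)$ is triangular and invertible. By the implicit function theorem, \eqref{eq1}--\eqref{eq3} have a solution for all small $\tau>0$, that is, for all large $p$. As $\tau\to0$ this solution converges to the one at $\tau=0$.

In particular $c<0$, so $0<\gamma<1$. The map $u$ is smooth away from the origin, because $\beta e_\vartheta$ is a smooth vector field on $S^2$. Its angular part is $C^1$-close to the identity. So $u$ is a homeomorphism with $\det Du>0$.

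\smallskip
\emph{Step 3. Admissibility.} Let $\Phi_0$ be the value of $\Phi$ at $t=0$, and let $\hat\lambda=(\Phi/\Phi_0)^{-1/p}\lambda$. From $\dot\Phi=\sigma\cdot\dot\lambda$ and $\sigma\cdot\lambda=p\Phi$ we get
\begin{equation}\label{level}
\sigma\cdot\frac{d\hat\lambda}{dt}=0.
\end{equation}
We have $\Phi=O(\tau^2)$ and $(\Phi/\Phi_0)^{-1/p}=1+O(\tau^3)$. Therefore
\[
\tau^{-2}(\hat\lambda-\one)\to E,\qquad\tau^{-1}(\sigma-\one)\to Z+\pi_0\one\qquad\text{in }C^1([0,1])
\]
for some function $\pi_0$. Since $\dot E\cdot\one=0$, Proposition~\ref{prop:model} gives (C1) and (C3) for $(\hat\lambda,\sigma)$ when $\tau$ is small.

At $t=0$ we have $\lambda_1=\lambda_2$, and $\sigma_1=\sigma_2$ by \eqref{eq2}. All inequalities in (C2) then follow from parts (ii) and (iii) of the proposition, except for $\lambda_1<\lambda_2$ near $t=1$. At $t=1$, formula \eqref{g} gives $\lambda_1=\gamma\lambda_2<\lambda_2$. By (ii), $\lambda_2-\lambda_1$ is decreasing on a fixed neighbourhood of $t=1$, so it is positive there. Thus $(\hat\lambda,\sigma)$ is admissible.

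\smallskip
\emph{Step 4. The norm.} Regard $u$ as a map from $\R^n$ to $\R^N$ that is independent of the last $n-3$ variables and has vanishing last $N-3$ components. Extend $\mathbf S$ by zeros. Let $F_0$ be the isotropic function given by Lemma~\ref{lem:ext} and Section~\ref{sec:iso} for the pair $(\hat\lambda,\sigma)$. By \eqref{level}, $F_0$ takes a constant value $c_*>F_0(0)$ on the matrices with singular values $(\hat\lambda(t),0)$.

Let $\|\cdot\|$ be the norm with unit ball $\{F_0\le c_*\}$. Its unit sphere is smooth and has positive principal curvatures. Hence $F=\|\cdot\|^p$ satisfies \eqref{F1} and \eqref{F2}. By construction $F(Du)=\Phi/\Phi_0$, and by fact (c), $DF(Du)$ is a multiple of $\mathbf S$. Euler's identity and $\sigma\cdot\lambda=p\Phi$ show that $DF(Du)=\mathbf S/\Phi_0$. By homogeneity this holds for all $r>0$.

Thus \eqref{system} holds on $\{r>0\}$. Both $|Du|^p$ and $|\mathbf S|$ are $O(r^{\tau c})$ as $r\to0$, with $\tau c>-2$. So $u\in W^{1,p}_{\rm loc}$, and a cut-off argument shows that $u$ is a weak solution across $\{r=0\}$. Finally, $|Du|$ is comparable to $r^{\gamma-1}$, which is unbounded. \qed

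\section{Proofs of Theorem~\ref{thm2} and Corollary~\ref{cor}}\label{sec:proof2}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Write the points of $\R^5$ as $(x,x',y)\in\R^2\times\R^2\times\R$, and put
\[
s=r_1=|x|,\qquad z=2r_2=|x'|,\qquad r^2=r_1^2+r_2^2,\qquad\xi=\frac{r_1^2-r_2^2}{r^2},\qquad t=\frac{1-\xi}2.
\]
Primes on functions now denote $\xi$-derivatives. Note that $s\partial_s\xi=-z\partial_z\xi=1-\xi^2$. Up to scaling, $W=r\xi$ is the function studied in \cite{Mo}. Its derivatives $W_i=\partial_{r_i}W$ satisfy
\begin{equation}\label{W}
W_1=\frac{r_1}r(2-\xi),\qquad W_2=-\frac{r_2}r(2+\xi),\qquad W_1^2-W_2^2=\xi^3,\qquad2W_2^2=4-3\xi^2-\xi^3.
\end{equation}

\emph{Step 1. Divergence-free fluxes.} For a function $g(\xi)$ set
\[
a_1=\frac{\frac12(3+\xi)g-(1-\xi^2)g'}{2-\xi},\qquad a_2=\frac{\frac12(3-\xi)g+(1-\xi^2)g'}{2+\xi},
\]
\begin{equation}\label{a}
a=a_1+a_2=\frac{(6+\xi^2)g-2(1-\xi^2)\,\xi g'}{4-\xi^2}.
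\end{equation}
With $\Psi=r_1^2r_2^2g/r$ we have $r_1r_2a_1W_1=\partial_{r_2}\Psi$ and $r_1r_2a_2W_2=-\partial_{r_1}\Psi$. Hence the field
\begin{equation}\label{flux}
a_1W_1\,\frac xs+2a_2W_2\,\frac{x'}z
\end{equation}
is divergence-free for $r>0$.

The function
\[
\varphi(\xi)=\frac52\,\xi^2(1-\xi^2)^{-7/4}\int_\xi^1\zeta^{-2}(1-\zeta^2)^{3/4}\,d\zeta
\]
is smooth on $[0,1]$ and vanishes at $0$, as one sees by expanding the integrand at the endpoints. It solves
\begin{equation}\label{phi}
(4+3\xi^2)\varphi-2\xi(1-\xi^2)\varphi'=5\xi.
\end{equation}
At a maximum point of $\varphi$ on $[0,1]$ the second term vanishes, so $0\le\varphi\le\frac57$. Differentiating \eqref{phi} gives
\[
(2+9\xi^2)\varphi'-2\xi(1-\xi^2)\varphi''=5-6\xi\varphi>0,
\]
and evaluation at a minimum point of $\varphi'$ shows that $\varphi'>0$.

Extend $\varphi$ to an odd $C^1$ function and let $g_0=\frac13(4-2\xi\varphi)$. By \eqref{phi}, the choice $g=g_0$ gives $a_1=1+\varphi$ and $a_2=1-\varphi$. The choice $g=\xi$ gives $a=\varpi$, where $\varpi=\xi(4+3\xi^2)/(4-\xi^2)$. This function is odd, with $\varpi'>0$ and $\varpi'(0)=1$.

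\smallskip
\emph{Step 2. The map and its stress.} Let $g$ be smooth, $\Lambda=\sqrt5/2$ and $B(\xi)=-e^{3\xi}$. For small $\epsilon>0$ define $u:\R^5\to\R\times\R^2$ by
\[
u=\Big(y+w,\ h\,\frac{x'}z\Big),\qquad w=\epsilon W,\qquad h=\Lambda z(1+\epsilon^2B).
\]
This map is Lipschitz, and smooth for $r>0$. In polar frames, $Du$ consists of a zero column, the angular entry $\lambda_1=h/z$ and the block
\[
P=\begin{pmatrix}w_s&w_z&1\\h_s&h_z&0\end{pmatrix}.
\]
Here
\[
w_s=\epsilon W_1,\quad w_z=\frac\epsilon2W_2,\quad h_s=4\Lambda\epsilon^2(1-\xi)B'\,\frac{r_1r_2}{r^2},\quad h_z=\Lambda+\Lambda\epsilon^2\big(B-(1-\xi^2)B'\big).
\]
Let $\lambda_2>\lambda_3$ be the singular values of $P$, and let $\mathbf C=PP^T$. Then $\mathbf C_{12}=\frac12\epsilon\Lambda W_2(1+O(\epsilon^2))$ and $\mathbf C_{22}-\mathbf C_{11}=\frac14+O(\epsilon^2)$. So $\lambda_2^2=\mathbf C_{22}+4\mathbf C_{12}^2$ and $\lambda_3^2=\mathbf C_{11}-4\mathbf C_{12}^2$, up to $O(\epsilon^4)$. By \eqref{W},
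\begin{equation}\label{E5}
\epsilon^{-2}\big(\lambda-(\Lambda,\Lambda,1)\big)\to E=\Big(\Lambda B,\ \ \Lambda\big(B-(1-\xi^2)B'+\tfrac12W_2^2\big),\ \ \tfrac12\xi^3\Big)
\end{equation}
smoothly on $[-1,1]$ as $\epsilon\to0$.

Let the stress $\mathbf S$ consist of the angular entry $\sigma_1$ and the block $\mathbf MP$, where
\[
\mathbf M=\mathsf aI+\mathsf b(\mathbf C-\mathbf C_{11}I).
\]
It has the same principal directions as $Du$, with $\sigma_i=\big(\mathsf a+\mathsf b(\lambda_i^2-\mathbf C_{11})\big)\lambda_i$ for $i=2,3$. Nothing depends on $y$. By \eqref{flux}, the first row of $\mathbf S$ is divergence-free if
\[
\mathsf aw_s+\mathsf b\mathbf C_{12}h_s=\epsilon a_1W_1,\qquad\mathsf aw_z+\mathsf b\mathbf C_{12}h_z=2\epsilon a_2W_2.
\]
Divide these equations by $\epsilon W_1$ and $\epsilon W_2/2$, respectively. The resulting linear system has coefficients that are smooth in $(\xi,\epsilon^2)$, and at $\epsilon=0$ it reads $\mathsf a=a_1$, $\mathsf a+\frac54\mathsf b=4a_2$. So it has a smooth solution, and
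\[
\mathsf a\to a_1,\qquad\mathsf b\to\tfrac45(4a_2-a_1),\qquad\mathbf M_{22}\to\tfrac45a.
\]

Let $m_1,m_2$ be the first two entries of the second row of $\mathbf MP$. The remaining components of $\dv\mathbf S$ vanish if we define
\[
\sigma_1=\partial_z(zm_2)+\frac zs\,\partial_s(sm_1).
\]
Here $m_2$ is smooth in $\xi$, and $m_1=\epsilon^2\tilde m(\xi)r_1r_2/r^2$ with $\tilde m$ smooth uniformly in $\epsilon$. Hence $\sigma$ is smooth in $\xi$, and
\begin{equation}\label{Z5}
\sigma\to Z[g]=\Big(\frac{a-(1-\xi^2)a'}\Lambda,\ \ \frac a\Lambda,\ \ a_1\Big)
\end{equation}
smoothly on $[-1,1]$.

At $\xi=1$ we have $\mathbf C_{12}=h_s=0$. Therefore $\lambda_1=\lambda_2$ and $\sigma_1=m_2=\sigma_2$ there. At $\xi=-1$ we have $W_2=-1$ and, up to $O(\epsilon^4)$,
\begin{gather*}
\sigma_2=(\mathbf M_{22}+\epsilon^2\Lambda^2\mathsf b)(h_z+\tfrac12\epsilon^2\Lambda),\qquad m_2=\mathbf M_{22}h_z+\tfrac14\epsilon^2\Lambda\mathsf b,\\
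\sigma_1-m_2=4\epsilon^2\tilde m=\epsilon^2\Lambda(32\mathbf M_{22}B'-6\mathsf b).
\end{gather*}
Consequently
\begin{equation}\label{end}
\sigma_2-\sigma_1=\epsilon^2\Lambda\big(\tfrac12\mathbf M_{22}+7\mathsf b-32\mathbf M_{22}B'\big)+O(\epsilon^4)\qquad\text{at }\xi=-1.
\end{equation}

\smallskip
\emph{Step 3. Admissibility.} Consider first $g=g_0+\eta\xi$ with a small $\eta>0$. Then $Z[g]=Z_0+\eta Z_1$, where $Z_0=(2/\Lambda,2/\Lambda,1+\varphi)$ and $Z_1=Z[\xi]$. Since $\varphi'>0$ and $E_3=\xi^3/2$, the function $\B[E,Z_0]$ is positive except at the diagonal point where $\xi=0$. At that point, \eqref{W}, \eqref{E5} and \eqref{Z5} give
\[
E'\cdot Z_1'=2B'(0)-B''(0)=3>0.
\]
Hence $\B[E,Z[g]]>0$ on $[0,1]^2$ for small $\eta$. For small $\eta$, the vector $Z=Z[g]$ also has the following properties.
\begin{itemize}
\item Its third component is positive and smaller than the other two, because $\frac27\le1+\varphi\le\frac{12}7<2/\Lambda$.
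\item Its second component minus its first is $(1-\xi^2)a'/\Lambda$, where $a'=\eta\varpi'>0$.
\item $\Pi\dot E\cdot\Pi\dot Z>0$ at $\xi=1$, because this holds for $\eta=0$.
\item $a>0$ and $4a_2-a_1>0$ at $\xi=-1$.
\end{itemize}
Moreover, $E_2-E_1$ is positive on $[-1,1)$ and has a simple zero at $\xi=1$.

The function $g$ is $C^2$, and smooth on each side of $0$. Mollifying it near $0$ therefore changes both $g$ and $\xi g'$ arbitrarily little in $C^2$. By \eqref{a}, it changes $a$ little in $C^2$ and $Z[g]$ little in $C^1$. So we can fix a smooth $g$ with all the properties above.

Now let $\epsilon$ be small. Then \eqref{E5} and \eqref{Z5} give (C1) and (C3). They also give (C2), except for the inequality $\sigma_1<\sigma_2$ near $\xi=-1$. There $\sigma_2-\sigma_1$ is increasing in $\xi$, and it is positive at $\xi=-1$ by \eqref{end}. Thus $(\lambda,\sigma)$ is admissible.

Extend $u$ trivially to a map from $\R^n$ to $\R^N$. Lemma~\ref{lem:ext} and Section~\ref{sec:iso} provide a smooth isotropic $F$ with $\nu I\le D^2F\le LI$ and $DF(Du)=\mathbf S$. This field is bounded, and divergence-free outside the subspace $\{r=0\}$ of codimension four. So $u$ is a weak solution on $\R^n$. The gradient $Du$ is homogeneous of degree zero in $(x,x')$ and is not constant. It is therefore discontinuous at every point of $\{r=0\}$.
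\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $F$ and $u$ be as above, with $F(0)=0$. We have $1\le|Du|\le R$ almost everywhere for some $R$. Write $\widetilde\max(f,g)=\frac12(f+g+\varrho(f-g))$, where $\varrho$ is smooth, convex and even, and equals the absolute value outside a small interval. The Hessian of $\widetilde\max(f,g)$ is bounded below by a convex combination of $D^2f$ and $D^2g$.

Let $c_1=\frac13\min_{|P|=1}F$, take $M$ large, and define $F_p$ by
\[
c_1F_p(P)=\begin{cases}
\widetilde\max\big(F-c_1,\ c_1|P|^p\big),&|P|\le1,\\
F-c_1,&1\le|P|\le R,\\
\widetilde\max\big(F-c_1,\ M(|P|^p-R^p)\big),&R\le|P|\le2R,\\
M(|P|^p-R^p),&|P|\ge2R.
\end{cases}
\]
The pieces agree near the interfaces, and $F_p=|P|^p$ near the origin. So $F_p$ satisfies \eqref{F1} and \eqref{F2}, and $\dv DF_p(Du)=0$.

For the second claim let $F_q=\widetilde\max\big(0,|P|^q-(2R)^q\big)$ and $F(x,P)=F_p(P)+a(x)F_q(P)$. Since $F_q$ vanishes near the range of $Du$, the map $u$ is still a solution. The field $D_PF$ equals $p|P|^{p-2}P$ for small $|P|$, and $(M/c_1)p|P|^{p-2}P+a(x)q|P|^{q-2}P$ for large $|P|$. In between it is smooth in $P$ and uniformly elliptic. As $a$ is bounded, this gives the growth, ellipticity and continuity conditions (A1)--(A4) of \cite{OSS}. Condition (A5) requires $D_PF=H'(x,|P|)(P/|P|+o(1))$ as $P\to0$, uniformly in $x$, and this holds because $q>p$.
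\end{proof}

\end{document}
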